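\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\w}{\mathsf{w}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}

\begin{document}

\title{The sharp amplitude threshold for nonlinear Landau damping}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\subsubsection*{Abstract}

We determine how large a perturbation of the Maxwellian can be before it stops
obeying Landau's decay law, on a torus that is large compared with the Debye
length. Let $\gamma$ be the smallest Landau rate, in units of the plasma
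frequency. Analytic perturbations of size $\eps\gamma^2$ damp for all times, at
essentially Landau's rate, with $\eps$ independent of the torus. A cosine
perturbation of size $K\gamma^2$, with $K$ large, keeps almost all of its
amplitude for a number of damping times of order $\log K$. In between, we derive
the single-wave model of particle trapping from the Vlasov-Poisson system. These
results prove the criterion predicted by O'Neil and Mazitov in 1965.

\section{Introduction}

Consider the Vlasov-Poisson system with Debye length $\kappa>0$,
\begin{equation}\label{VP}
\pa_t f+v\cdot\nabla_x f+E\cdot\nabla_v f=0,\qquad
\kappa^2\,\nabla_x\cdot E=\rho-1,\qquad \rho=\int f\,dv,
\end{equation}
where $x\in\TT^d=(\RR/2\pi\ZZ)^d$, $v\in\RR^d$, and $E$ is a gradient. The measure
on $\TT^d$ is normalized to one. Dividing $t$ and $x$ by $\kappa$ gives the usual
system on a torus of side $2\pi/\kappa$. We write
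$$
f=\mu+h,\qquad \mu(v)=(2\pi)^{-d/2}e^{-|v|^2/2},
$$
with an initial perturbation $h^0$ of zero mass, and we take $\kappa$ small.

Landau \cite{Landau} solved the linearized problem. Its least damped modes are the
Langmuir waves with $|k|=1$. They travel at a speed $c\sim1/\kappa$ and decay like
$e^{-\Gamma t}$, where
\begin{equation}\label{rate}
\gamma:=\kappa\Gamma=\sqrt{\frac\pi8}\,\kappa^{-3}
e^{-\frac1{2\kappa^2}-\frac32}\big(1+O(\kappa^2)\big).
\end{equation}
The numbers $c$ and $\Gamma$ are defined precisely in Lemma \ref{lem-roots}.

O'Neil \cite{ONeil} and Mazitov \cite{Mazitov} argued that this prediction has a
narrow range of validity. A wave with field amplitude $|E|$ traps particles, which
bounce in its troughs at the frequency $\omega_B=|E|^{1/2}$. Landau's law should
hold if $\omega_B\ll\Gamma$, and the damping should stop if $\omega_B\gg\Gamma$.
A density perturbation of size $a$ creates a field of size $a/\kappa^2$, so the
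predicted threshold is $a\sim\gamma^2$. See \cite{Is,Man,LD} for later numerical
and formal studies.

Nonlinear Landau damping was proved by Mouhot and Villani \cite{MV}. The proof was
simplified, and the regularity lowered, in \cite{BMM,GNR} and finally in
\cite{IPWW}, which reaches the Gevrey-$3$ class. Plasma echoes obstruct the theory
at lower regularity \cite{Bed,Luo}. All these works fix the torus, and their
smallness conditions depend on the Penrose constant in a way that is not
optimized. Large tori are considered in \cite{HL} for the screened interaction,
which has no weakly damped Langmuir waves. As far as we know, the sharp size of
admissible perturbations has not been identified for \eqref{VP}.

We prove both halves of O'Neil's criterion. Let $\wh h_k(\eta)$ be the Fourier
transform of $h$ in $(x,v)$. For a function $\phi$ of $\eta$, set
$$
\phi^*(\eta)=\sum_{|\alpha|\le2}\ \sup_{|\xi|\le1}|\pa^\alpha\phi(\eta+\xi)|,
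\qquad\text{and}\qquad
\|h^0\|=\sum_{k\in\ZZ^d}\int e^{|k|+\Gamma|\eta|}\,(\wh h^0_k)^*(\eta)\,d\eta .
$$
This norm asks for a radius of analyticity in $v$ of only $\Gamma$. For instance,
$\|\mu\cos x_1\|$ is bounded uniformly in $\kappa$.

\begin{theorem}\label{theo-damping}
Let $d\ge1$ and $0<\theta<1$. There are positive constants $\kappa_0,\eps,C$,
depending only on $d$ and $\theta$, with the following property. If
$\kappa\le\kappa_0$ and
$$
\|h^0\|\le\eps\gamma^2,
$$
then \eqref{VP} has a global solution which satisfies, for all $t\ge0$,
\begin{align}
\kappa^2\|E(t)\|_{L^\infty}&\le C\|h^0\|\,e^{-\theta\Gamma t},\label{decay}\\
\kappa^2\|E(t)-E^{\rm lin}(t)\|_{L^\infty}
&\le C\gamma^{-2}\|h^0\|^2\,e^{-\theta\Gamma t}.\notag
\end{align}
Here $E^{\rm lin}$ is the field of the linearized problem with the same data.
Moreover, $h(t,x+vt,v)$ converges uniformly as $t\to\infty$.
\end{theorem}

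\begin{theorem}\label{theo-arrest}
There are absolute constants $K_0,\delta_0>0$ with the following property. Let
$K\ge K_0$, let $\kappa$ be small enough depending on $K$, and let
\begin{equation}\label{datum}
f(0,x,v)=\mu(v)\big(1+4K\gamma^2\cos x_1\big).
\end{equation}
Then the coefficient $E_1$ of $e^{ix_1}$ in the electric field satisfies
$$
\max_{t\le\tau\le t+4\kappa}|E_1(\tau)|\ge\big(1-K^{-1/4}\big)|E_1(0)|
\qquad\text{for all}\quad 0\le t\le\delta_0\Gamma^{-1}\log K .
$$
\end{theorem}

The maximum only accounts for the plasma oscillation, whose period is about
$2\pi\kappa$. Over the same time interval, Landau's law predicts a decay by the
factor $K^{-\delta_0}$. Thus \eqref{decay} fails for \eqref{datum} once $K$ is large.
The largest ball on which \eqref{decay} holds therefore has a radius between two
fixed multiples of $\gamma^2$.

Theorem \ref{theo-arrest} comes from a description of the dynamics at the
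threshold. Let $d=1$ and $j=\int vf\,dv$. We use the variables
$$
T=\Gamma t,\qquad y=x-ct,\qquad w=(v-c)/\Gamma,
$$
and introduce the rescaled perturbation and the amplitude of the right-moving
wave,
\begin{equation}\label{scaled}
G^\kappa(T,y,w)=\frac{h(t,x,v)}{\Gamma\mu'(c)},\qquad
A^\kappa(T)=\frac{e^{ict}}{2\Gamma^2}\Big(E_1(t)-\frac{i}{\kappa}\,j_1(t)\Big).
\end{equation}
Subscripts denote Fourier coefficients in $x$ or $y$. The \emph{single-wave model}
is
\begin{equation}\label{SW}
\pa_TG+w\pa_yG+\cE\pa_wG=-\cE,\qquad \cE=2\Re(Ae^{iy}),\qquad
\dot A=\frac1\pi\int_\RR G_1\,dw .
\end{equation}
The last integral is a principal value, made precise in \eqref{weak}. The model
has no parameter, and its linearization with $G(0)=0$ is $\dot A=-A$. Finally, let
$$
\mathcal F=\iint\Big(f\log\frac f\mu-f+\mu\Big)dx\,dv+\frac{\kappa^2}2\int E^2dx
$$
be the free energy.

\begin{theorem}\label{theo-SW}
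Let $d=1$. For $\kappa\to0$, let $f^\kappa\ge0$ be classical solutions of \eqref{VP}
with Gaussian decay in $v$, and assume that $\mathcal F\le C_0\kappa^2\Gamma^4$ at
$t=0$. Assume also that $A^\kappa(0)\to A^0$ and that
$G^\kappa(0)\to G^0\in C_c^\infty(\TT\times\RR)$ in distributions. Then
$A^\kappa\to A$ locally uniformly on $[0,\infty)$, and $G^\kappa(T)\to G(T)$ in
distributions for every $T$. Here $(A,G)$ is the unique solution of \eqref{SW}
with data $(A^0,G^0)$.
\end{theorem}

Models of the form \eqref{SW} are standard in plasma physics
\cite{ONeil,OWM,dC,BMT}. They also guide the recent linear stability theory of
small BGK waves \cite{BGHP}. The derivations from \eqref{VP} that we know of are
formal.

The proofs rest on the following points.

\begin{itemize}
\item The Penrose constant is exponentially small, yet the linearized flow is
bounded uniformly in $\kappa$, in an $L^1$ norm on the Fourier side with two
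moments in $v$. The small constant appears only in the time integral of the
field. That integral costs $\Gamma^{-1}$, and the gradient of a perturbation
sheared for a time $\Gamma^{-1}$ costs another $\Gamma^{-1}$.

\item In this norm both the transport term and the echoes obey a bilinear
estimate, so a contraction suffices. We take the shrinking radius of analyticity
from \cite{BMM,GNR}, and Wiener-type norms already appear in \cite{MV}. The
separation of the Langmuir poles from the rest of the resolvent is studied on the
whole space in \cite{BMM2,HKNR}.

\item At the threshold no regularity needs to be propagated. The free energy
bounds the fluctuation $\sqrt f-\sqrt\mu$, as in the theory of hydrodynamic limits
\cite{BGL}, and it does so at exactly the scale of the resonant layer. The
non-resonant modes of the field are time derivatives of small quantities, which
lets us pass to the limit in the nonlinear term.

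\item For large amplitudes, we compare $G$ with a function of the particle energy
in a slowly varying wave.
\end{itemize}

We make no claim about the limit $t\to\infty$ above the threshold. Whether the
field of \eqref{datum} persists forever is left open.

Section 2 defines the norms. Sections 3 and 4 prove Theorem \ref{theo-damping},
Section 5 proves Theorem \ref{theo-SW}, and Section 6 proves Theorem
\ref{theo-arrest}. Constants $C$ never depend on $\kappa$.

\section{Analytic spaces}

Let $g(t,x,v)=h(t,x+vt,v)$. Then \eqref{VP} becomes
\begin{equation}\label{eq-g}
\pa_t\wh g_k(t,\eta)+E_k(t)\cdot\wh{\nabla\mu}(\eta-kt)=\wh N_k(t,\eta),\qquad
i\kappa^2k\cdot E_k(t)=\wh g_k(t,kt),
\end{equation}
where $E_0=0$, $E_k$ is parallel to $k$, and $N=Q(E,g)$ is given by
\begin{equation}\label{def-Q}
\wh N_k(t,\eta)=-i\sum_{l\ne0}E_l(t)\cdot(\eta-kt)\,\wh g_{k-l}(t,\eta-lt).
\end{equation}
We will use that $\wh N_k(t,kt)=0$.

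Set $\langle k,\eta\rangle=1+|k|+\Gamma|\eta|$, which is subadditive, and
$$
\lambda(t)=\theta+\vartheta(1+\Gamma t)^{-1/2},\qquad \vartheta=(1-\theta)/2 .
$$
At time $t$ we use the weights
$\w_\sigma(t;k,\eta)=e^{\lambda(t)\langle k,\eta\rangle}\langle k,\eta\rangle^\sigma$
and the norms
$$
\|g(t)\|_\sigma=\sum_k\int\w_\sigma(t;k,\eta)\,\wh g_k^{\,*}(t,\eta)\,d\eta,\qquad
|E(t)|_\sigma=\sum_{k\ne0}\w_\sigma(t;k,kt)|E_k(t)| .
$$
The solution is sought in the Banach space with norm
$\|(E,g)\|_X=\mathcal N[E]+\kappa^{-1}\mathcal G[g]$, where
$$
\mathcal N[E]=\sup_t|E(t)|_3+\Gamma\int_0^\infty|E(t)|_3\,dt,\qquad
\mathcal G[g]=\sup_t\|g(t)\|_2+\int_0^\infty|\lambda'(t)|\,\|g(t)\|_3\,dt .
$$

Three elementary facts will be used. First, $\langle k,kt\rangle\ge|k|(1+\Gamma t)$,
and so
\begin{equation}\label{gain}
|E(t)|_\sigma\le(1+\Gamma t)^{\sigma-3}|E(t)|_3\qquad(\sigma\le3).
\end{equation}
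Second, the weights are comparable on unit balls. Hence, for every point $\eta_0$,
every line $\ell\subset\RR^d$ and $|\alpha|\le2$,
\begin{equation}\label{trace}
\big(\w_\sigma|\pa^\alpha\phi|\big)(\eta_0)+\int_\ell\w_\sigma|\pa^\alpha\phi|
\le C\int_{\RR^d}\w_\sigma\,\phi^*\,d\eta .
\end{equation}
Third, let $\omega(s)=e^{\lambda(0)\Gamma s}(1+\Gamma s)^3$ for $s\ge0$. This function
is submultiplicative, and
\begin{equation}\label{shift}
\w_3(t;k,\eta)\le\w_3(t';k,kt')\,\omega(|\eta-kt'|)\qquad(t'\le t).
\end{equation}

\section{Linear Landau damping}

In this section $N$ is a given source with $\wh N_k(t,kt)=0$, and we solve the
linear problem \eqref{eq-g} with $g(0)=h^0$.

\subsection{Equation on the field}

Fix $k\ne0$. Put $\bn=k/|k|$, $p=\kappa|k|$, $s=|k|t$, and write $E_k(t)=k\,e_k(s)$.
Then $g=g^N+g^\mu$, with
\begin{equation}\label{split}
g^N(t)=h^0+\int_0^tN(\tau)\,d\tau,\qquad
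\wh g^\mu_k(t,\eta)=-\int_0^{s}e_k(s')\,\psi(\eta-s'\bn)\,ds',
\end{equation}
where $\psi(\eta)=i\,\bn\cdot\eta\,e^{-|\eta|^2/2}$ and $\wh g^\mu_0=0$. Evaluating at
$\eta=s\bn$ gives
$$
ip^2e_k+i\,(se^{-s^2/2})*e_k=S_k,\qquad S_k(s):=\wh g^N_k(t,kt).
$$
All functions of $s$ are extended by zero to $s<0$. Let
$\widetilde e(z)=\int e^{izs}e(s)\,ds$, and introduce the entire function
$$
Z(z)=-\int_0^\infty se^{-s^2/2}e^{izs}\,ds .
$$
If $\mu_1$ is the one-dimensional Maxwellian, then
$Z(z)=\int\mu_1'(v)(v-z)^{-1}dv$ for $\Im z>0$. We find
$i(p^2-Z)\widetilde e_k=\widetilde S_k$, which we write as
\begin{equation}\label{conv}
e_k=\cR_p*b_k,\qquad b_k=(\pa_s+2)^2S_k,\qquad
\widetilde{\cR}_p(z)=\frac{i}{(z+2i)^2(p^2-Z(z))} .
\end{equation}
The derivatives in $b_k$ are taken in the sense of distributions on $\RR$.

\subsection{Landau roots}

Integrating by parts, we have, for $\Im z\ge-1$ and $|z|\to\infty$,
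\begin{equation}\label{Z-asym}
Z(z)=z^{-2}+3z^{-4}+O(|z|^{-6}),
\end{equation}
and this expansion may be differentiated. On the real axis, $\Im Z=\pi\mu_1'$.

\begin{lemma}\label{lem-roots}
For $p\ge0$, the equation $Z(z)=p^2$ has no root with $\Im z\ge0$. For small $p>0$
it has roots $z_\pm=\pm c_p-i\Gamma_p$, with
\begin{equation}\label{roots}
c_p^2=p^{-2}+3+O(p^2),\qquad \Gamma_p=\frac\pi2\,c_p^4\,\mu_1(c_p)\big(1+O(p^2)\big).
\end{equation}
\end{lemma}

\begin{proof}
For $\Im z>0$ we have $\Im(zZ)=\Im z\int v\mu_1'|v-z|^{-2}dv<0$, whereas
$\Im(zp^2)\ge0$. On the real axis, $Z$ is real only at $0$, and $Z(0)=-1$. This
proves the first claim.

By \eqref{Z-asym} and Rouch\'e's theorem, there is a root $z_+=1/p+O(p)$, and
$z_+^2=p^{-2}+3+O(p^2)$. Expand $Z$ at $c_p=\Re z_+$, where
$Z'=-2c_p^{-3}(1+O(p^2))$. The imaginary part of $Z(z_+)=p^2$ reads
$\pi\mu_1'(c_p)+2\Gamma_pc_p^{-3}(1+O(p^2))=0$. This gives \eqref{roots}. The root
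$z_-$ comes from the symmetry $Z(-\bar z)=\overline{Z(z)}$.
\end{proof}

We set $c=c_\kappa$ and $\Gamma=\Gamma_\kappa$, so that \eqref{rate} holds. Either
$|k|=1$ or $|k|\ge\sqrt2$. Hence \eqref{roots} shows that $\Gamma_p\ge\Gamma$ whenever
$p=\kappa|k|$ is smaller than a suitable absolute constant.

\subsection{Resolvent estimates}

\begin{lemma}\label{lem-factor}
There are absolute constants $p_0,\delta>0$ such that $\cR_p=L_p+L_p*\phi_p$, where
$\int_0^\infty e^{\delta s}|\phi_p|\,ds\le C$ and
$$
L_p(s)=\frac{e^{-iz_+s}-e^{-iz_-s}}{2c_pp^2}\quad(p\le p_0),\qquad
L_p(s)=\frac{se^{-2s}}{ip^2}\quad(p>p_0).
$$
\end{lemma}

\begin{proof}
Let $\Phi_p=\widetilde\cR_p/\widetilde L_p$. It suffices to show that $\Phi_p$ is
holomorphic in $\Im z\ge-2\delta$, with $|\Phi_p-1|\le C(1+|z|)^{-1}$ there. Indeed,
the Paley-Wiener theorem then gives $\Phi_p-1=\widetilde\phi_p$ with
$\|e^{2\delta s}\phi_p\|_{L^2}\le C$.

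Let $p$ be small. Then $\widetilde L_p=i/P_0$ and
$$
\Phi_p=\frac{z^2}{(z+2i)^2}\,\frac{P_0}{P},\qquad
P=z^2(p^2-Z),\qquad P_0=p^2(z-z_+)(z-z_-).
$$
Write $z^2Z=1+Z_1$, so that $Z_1=O(|z|^{-2})$ and $Z_1'=O(|z|^{-3})$. We have
$$
P-P_0=(p^2c_p^2-1)+p^2\Gamma_p^2-2ip^2\Gamma_pz-Z_1(z),
$$
and $\Gamma_p\le p^3$. Consider $z$ with $|z|\ge1$ and $\Im z\ge-1$.

Outside the discs $|z-z_\pm|\le1/(2p)$ we have $|P_0|\ge(1+p^2|z|^2)/C$ and
$|P-P_0|\le C(p^2+p^5|z|+|z|^{-2})$. Inside these discs $|P_0|\ge p|z-z_\pm|/C$.
There $P-P_0$ vanishes at $z_\pm$ and has derivative $O(p^3)$, so
$|P-P_0|\le Cp^3|z-z_\pm|$. In both cases $|P/P_0-1|\le C/|z|$. This proves the
claim for $|z|\ge r_0$, with $r_0$ an absolute constant.

By Lemma \ref{lem-roots}, $|Z|$ is bounded below on
$\{|z|\le r_0,\ \Im z\ge-2\delta\}$ if $\delta$ is small. So is $|p^2-Z|$ for
$p\le p_0$, if $p_0$ is small. Thus $\Phi_p=P_0(z+2i)^{-2}(p^2-Z)^{-1}$ is bounded
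on this set.

For $p>p_0$ we have $\Phi_p=p^2/(p^2-Z)$. By Lemma \ref{lem-roots},
\eqref{Z-asym} and compactness, $|p^2-Z|\ge p^2/C$ in $\Im z\ge-2\delta$, after
decreasing $\delta$. The claim follows from \eqref{Z-asym}.
\end{proof}

Since $L_p(0)=0$, the derivative $\cR_p'$ contains no Dirac mass. From now on
$\kappa_0\le p_0$ is so small that $\omega(s)\le Ce^{\delta s}$, and we assume
$\delta\le1$.

\begin{lemma}\label{lem-kernel}
Let $p=\kappa|k|$ with $k\neq0$, and let $\cR$ be either $\cR_p$ or $p\cR_p'$. Then
\begin{equation}\label{ker1}
\sup_s\omega|\cR|+\Gamma\int_0^\infty\omega|\cR|\,ds\le Cp^{-1}.
\end{equation}
Moreover, for every $s\ge0$ the function
$J_s(\eta)=\int_0^s\cR(s')\psi(\eta-s'\bn)\,ds'$ satisfies
\begin{equation}\label{ker2}
\int\omega(|\eta|)\,J_s^*(\eta)\,d\eta\le C .
\end{equation}
\end{lemma}

\begin{proof}
Since $\omega$ is submultiplicative and $\int\omega|\phi_p|\le C$, both estimates
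are preserved by convolution with $\phi_p$. We may therefore replace $\cR_p$ by
$L_p$. For $p>p_0$ they follow from $|L_p|+p|L_p'|\le Cp^{-1}e^{-3s/2}$.

For $p\le p_0$, both $L_p$ and $pL_p'$ are combinations of $e^{-iz_\pm s}$ with
coefficients $O(p^{-1})$. As $\Gamma_p\ge\Gamma$ and $\lambda(0)<1$,
\begin{equation}\label{omega}
\sup_s\omega e^{-\Gamma_ps}+\Gamma_p\int_0^\infty\omega e^{-\Gamma_ps}ds\le C,
\end{equation}
which gives \eqref{ker1}.

For \eqref{ker2}, take $z=z_\pm$ and coordinates $\eta=(\eta_1,\eta')$ with
$\eta_1=\eta\cdot\bn$. We have
$$
\int_0^se^{-izs'}\psi(\eta-s'\bn)\,ds'=\Psi(\eta)-e^{-izs}\Psi(\eta-s\bn),
$$
where, for $|\alpha|\le2$,
$$
\pa^\alpha\Psi(\eta)=e^{-iz\eta_1}\int_{-\infty}^{\eta_1}e^{iz\xi}\,
(\pa^\alpha\psi)(\xi,\eta')\,d\xi .
$$
Here $\pa^\alpha\psi$ is a Gaussian times a polynomial of degree at most three. If
$\eta_1\le0$, one integration by parts bounds $|\pa^\alpha\Psi|$ by
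$Cpe^{-|\eta|^2/4}$. If $\eta_1>0$, we write
$\int_{-\infty}^{\eta_1}=\int_\RR-\int_{\eta_1}^\infty$. The second integral is treated
in the same way. The first is a Gaussian Fourier transform, and is at most
$$
Cc_p^3e^{-c_p^2/2}e^{-|\eta'|^2/4}\le Cp\,\Gamma_p\,e^{-|\eta'|^2/4}
$$
by \eqref{roots}. Therefore
$$
|\pa^\alpha\Psi(\eta)|\le Cp\Big(e^{-|\eta|^2/4}
+\mathbf 1_{\eta_1>0}\,\Gamma_pe^{-\Gamma_p\eta_1}e^{-|\eta'|^2/4}\Big).
$$
By \eqref{omega}, $\int\omega(|\eta|)\Psi^*d\eta\le Cp$. The translated term
$e^{-izs}\Psi(\eta-s\bn)$ obeys the same bound, since $\omega(s)e^{-\Gamma_ps}\le C$.
The factor $p$ cancels the coefficient $O(p^{-1})$.
\end{proof}

\subsection{Analytic estimates}

A source acting at time $\tau$ affects the field only through its values on the
half-lines $\{kt:t\ge\tau\}$. Accordingly, we set
\begin{multline*}
\mathcal S[N]=\sum_{k\ne0}\int_0^\infty\Big[\w_3(\tau;k,k\tau)\,
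|\nabla_\eta\wh N_k(\tau,k\tau)|\\
+\sum_{|\alpha|\le2}\int_\tau^\infty\w_3(t;k,kt)\,
|\pa_\eta^\alpha\wh N_k(\tau,kt)|\,|k|\,dt\Big]d\tau .
\end{multline*}

\begin{proposition}\label{prop-lin}
The solution of the linear problem \eqref{eq-g} satisfies
$$
\|(E,g)\|_X\le C\kappa^{-2}\|h^0\|
+C\kappa^{-1}\Big(\int_0^\infty\|N(t)\|_2\,dt+\mathcal S[N]\Big).
$$
\end{proposition}

\begin{proof}
We have $(\wh g^N_k)^*(t)\le(\wh h_k^0)^*+\int_0^t\wh N_k^*(\tau)\,d\tau$. The weights
decrease in time, and
$\int_\tau^\infty|\lambda'(t)|\w_3(t;k,\eta)\,dt\le\w_2(\tau;k,\eta)$. Hence
$$
\mathcal G[g^N]\le C\|h^0\|+2\int_0^\infty\|N(t)\|_2\,dt .
$$

Next,
$$
S_k(s)=\wh h^0_k(s\bn)\mathbf 1_{s>0}
+\int_0^\infty\wh N_k(\tau,s\bn)\mathbf 1_{s>|k|\tau}\,d\tau .
$$
Since $\wh N_k(\tau,k\tau)=0$, applying $(\pa_s+2)^2$ to the integrand produces a
single boundary term. It is a Dirac mass at $s=|k|\tau$, with coefficient
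$\bn\cdot\nabla_\eta\wh N_k(\tau,k\tau)$. Thus
$b_k=b_k^\sharp+\wh h^0_k(0)\,\delta'_{s=0}$, where $b_k^\sharp$ is a measure, and
$$
e_k=\cR_p*b_k^\sharp+p^{-1}\wh h_k^0(0)\;p\cR_p' .
$$
Define
$$
\beta_k=\int\w_3(s/|k|;k,s\bn)\,d|b^\sharp_k|(s)+p^{-1}\w_3(0;k,0)|\wh h^0_k(0)| .
$$
By \eqref{trace}, $\sum_k\beta_k\le C\kappa^{-1}\|h^0\|+C\mathcal S[N]$.

Recall that $|E_k|=|k||e_k|$, that $|k|\,dt=ds$, and that $p=\kappa|k|\ge\kappa$. Then
\eqref{shift} and \eqref{ker1} give $\mathcal N[E]\le C\kappa^{-1}\sum_k\beta_k$.

Finally, by \eqref{split}, $\wh g_k^\mu(t)$ is a superposition of the functions
$J_{s-s'}(\eta-s'\bn)$ with $s'\le s$. Hence \eqref{shift} and \eqref{ker2} give
$\sup_t\|g^\mu(t)\|_3\le C\sum_k\beta_k$. This bounds $\mathcal G[g^\mu]$, because
$\int|\lambda'|\,dt\le1$.
\end{proof}

\section{Nonlinear Landau damping}

Let $N=Q(E,g)$ be given by \eqref{def-Q}, where $E$ and $g$ are now arbitrary.
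Since $|\lambda'|=\frac12\vartheta\Gamma(1+\Gamma t)^{-3/2}$, we have
\begin{equation}\label{master}
\Gamma^{-1}\int_0^\infty|E|_3\Big(\|g\|_1+(1+\Gamma t)^{-3/2}\|g\|_3\Big)dt
\le C\Gamma^{-2}\mathcal N[E]\,\mathcal G[g].
\end{equation}
We bound both source terms of Proposition \ref{prop-lin} by the left side of
\eqref{master}.

\subsection{Bounds on the transport term}

\begin{lemma}\label{lem-transport}
We have $\int_0^\infty\|N(t)\|_2\,dt\le C\Gamma^{-2}\mathcal N[E]\,\mathcal G[g]$.
\end{lemma}

\begin{proof}
With $\eta'=\eta-lt$, formula \eqref{def-Q} gives
$$
\wh N_k^*(\eta)\le C\sum_l|E_l|\,(1+|\eta-kt|)\,\wh g_{k-l}^{\,*}(\eta').
$$
As $\eta-kt=\eta'-(k-l)t$, we have
$1+|\eta-kt|\le\Gamma^{-1}(1+\Gamma t)\langle k-l,\eta'\rangle$. Using
$\langle k,\eta\rangle\le\langle l,lt\rangle+\langle k-l,\eta'\rangle$, we obtain
$$
\|N\|_2\le C\Gamma^{-1}(1+\Gamma t)\big(|E|_2\|g\|_1+|E|_0\|g\|_3\big).
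$$
It remains to apply \eqref{gain} and \eqref{master}.
\end{proof}

\subsection{Bounds on the echoes}

\begin{lemma}\label{lem-echo}
We have $\mathcal S[N]\le C\Gamma^{-2}\mathcal N[E]\,\mathcal G[g]$.
\end{lemma}

\begin{proof}
Fix $\tau\le t$, and let $\eta'=kt-l\tau$, $T=\Gamma t$, $T'=\Gamma\tau$. For
$|\alpha|\le2$,
$$
|\pa^\alpha_\eta\wh N_k(\tau,kt)|\le C\big(1+|k|(t-\tau)\big)\sum_l|E_l(\tau)|
\sum_{|\alpha'|\le2}|\pa^{\alpha'}\wh g_{k-l}(\tau,\eta')| .
$$
We compare the growing factor with the loss of radius between $\tau$ and $t$. Let
$$
q=\Gamma\big(1+|k|(t-\tau)\big)\,
e^{-(\lambda(\tau)-\lambda(t))\langle k,kt\rangle}.
$$
We claim that
\begin{equation}\label{claim}
q\le C\min\big\{(1+T')^{1/2},\ \langle k-l,\eta'\rangle\big\}.
\end{equation}
Put $r=|k|(T-T')$. From $\langle k,kt\rangle\ge|k|(1+T)$ and
$$
\lambda(\tau)-\lambda(t)\ge\frac{\vartheta\,(T-T')}{2(1+T)\sqrt{1+T'}},
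$$
we get $q\le(1+r)\exp\big(-\vartheta r/(2\sqrt{1+T'})\big)$. This gives the first bound
in \eqref{claim}. It also gives $q\le C$ when $r\ge T'/2$.

Suppose that $r<T'/2$, and note that $r=|\Gamma\eta'-(k-l)T'|$. If $k=l$, then
$r=\Gamma|\eta'|$. If $k\ne l$, then $\Gamma|\eta'|\ge T'-r\ge r$. In both cases
$q\le1+r\le\langle k-l,\eta'\rangle$, and \eqref{claim} is proved.

Now use $\langle k,kt\rangle^3\le4\langle l,l\tau\rangle^3+4\langle k-l,\eta'\rangle^3$.
We pair the first term with the second bound in \eqref{claim}, and the second
term with the first bound. As $t$ varies, $\eta'$ runs along a line with arc length
$|k|\,dt$. By \eqref{trace}, the contribution of the time $\tau$ to the second part
of $\mathcal S[N]$ is at most
$$
C\Gamma^{-1}\Big(|E(\tau)|_3\|g(\tau)\|_1+(1+T')^{1/2}|E(\tau)|_0\|g(\tau)\|_3\Big).
$$
For the first part of $\mathcal S[N]$, we have
$$
|\nabla_\eta\wh N_k(\tau,k\tau)|\le\sum_l|E_l(\tau)|\,|\wh g_{k-l}(\tau,(k-l)\tau)| .
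$$
By \eqref{trace}, its contribution is at most $C(|E|_3\|g\|_0+|E|_0\|g\|_3)$, which
is smaller. We conclude by \eqref{gain} and \eqref{master}.
\end{proof}

\subsection{Proof of Theorem \ref{theo-damping}}

Let $Y^{\rm lin}$ be the solution of \eqref{eq-g} with $N=0$ and data $h^0$. For
$Y=(E,g)$ and $Y'=(E',g')$, let $\mathcal B(Y,Y')$ be the solution with
$N=Q(E,g')$ and zero data. Proposition \ref{prop-lin} and Lemmas
\ref{lem-transport} and \ref{lem-echo} give
$$
\|Y^{\rm lin}\|_X\le C\kappa^{-2}\|h^0\|,\qquad
\|\mathcal B(Y,Y')\|_X\le C\Gamma^{-2}\|Y\|_X\|Y'\|_X .
$$
Suppose that $\|h^0\|\le\eps\kappa^2\Gamma^2$ with $\eps$ small. Then the map
$Y\mapsto Y^{\rm lin}+\mathcal B(Y,Y)$ is a contraction on the ball of radius
$2C\kappa^{-2}\|h^0\|$. Its fixed point solves \eqref{VP}, and
$$
\|Y-Y^{\rm lin}\|_X\le C\kappa^{-2}\gamma^{-2}\|h^0\|^2 .
$$
Since $\|E(t)\|_{L^\infty}\le e^{-\theta\Gamma t}|E(t)|_3$, both bounds of the theorem
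follow. Finally, $\pa_t\wh g$ is integrable in time with values in
$\ell^1_kL^1_\eta$, so $g(t)$ converges uniformly.\qed

\section{The critical regime}

We now prove Theorem \ref{theo-SW}. Here $d=1$, and constants may depend on $C_0$.
By \eqref{roots},
\begin{equation}\label{mu-c}
\kappa c\to1,\qquad \mu'(c)=-c\mu(c)=-\frac2\pi\kappa^3\Gamma\,(1+o(1)).
\end{equation}
For $M\ge1$, let
$$
\varphi_M(w)=\frac{w}{w^2+M^2},\qquad \chi_M(w)=1-w\varphi_M(w)=\frac{M^2}{w^2+M^2}.
$$
A \emph{solution} of \eqref{SW} is a pair $(A,G)$ with the following properties.
The function $A$ is continuous. The function $G$ is locally bounded in time with
values in $L^2(\TT\times\RR)$, and solves the transport equation in \eqref{SW}.
For every $M\ge1$,
\begin{equation}\label{weak}
B_M:=A-\frac i\pi\int\varphi_MG_1\,dw\quad\text{satisfies}\quad
\dot B_M=\frac1\pi\int\chi_MG_1\,dw-\frac i\pi\int\varphi_M'(\cE G)_1\,dw .
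\end{equation}
Letting $M\to\infty$ in \eqref{weak} gives
$\dot A=\lim_M\frac1\pi\int\chi_MG_1\,dw$ in distributions. Since $\cE$ is smooth in
$y$ and $G^0$ is smooth, $G$ is given by the method of characteristics and is
smooth in $(y,w)$.

\subsection{Bounds from the free energy}

Mass, entropy and energy are conserved, and therefore so is $\mathcal F$. Let
$m=\sqrt\mu$ and $u=\sqrt f-m$, so that $h=2mu+u^2$. From
$f\log(f/\mu)-f+\mu\ge u^2$ we obtain, for all times,
\begin{equation}\label{apriori}
\|u\|_{L^2}\le C\kappa\Gamma^2,\qquad \|E\|_{L^2}\le C\Gamma^2,\qquad
\|E\|_{L^\infty}\le C\kappa^{-2}\|h\|_{L^1}\le C\kappa^{-1}\Gamma^2 .
\end{equation}
Young's inequality gives $\frac14v^2f\le f\log(f/\mu)-f+\mu e^{v^2/4}$. Using it
for $|v|\ge10c$, and \eqref{apriori} for $|v|\le10c$, we get
\begin{equation}\label{moment}
\iint|v|\,u^2\,dx\,dv\le C\kappa\Gamma^4 .
\end{equation}
In particular $|j_1|\le C\kappa\Gamma^2$, and $A^\kappa$ is bounded.

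In the variables $(T,y,w)$, define
$$
\cE^\kappa=\frac E{\Gamma^2},\qquad U=\frac{2m(c)\,u}{\Gamma\mu'(c)},\qquad
G^\flat=\frac{u^2}{\Gamma\mu'(c)},\qquad \beta(w)=\frac{m(c+\Gamma w)}{m(c)} .
$$
Then $G^\kappa=\beta U+G^\flat$. By \eqref{mu-c} and \eqref{apriori},
\begin{equation}\label{bounds}
\|U\|_{L^2_{y,w}}+\|\cE^\kappa\|_{L^2_y}\le C,\qquad
\|\cE^\kappa\|_{L^\infty_y}\le C\kappa^{-1},\qquad
\|G^\flat\|_{L^1_{y,w}}\le C\Gamma\kappa^{-1}.
\end{equation}
Since $\sqrt f$ is constant along characteristics,
\begin{equation}\label{eq-U}
\pa_TU+w\pa_yU+\cE^\kappa\pa_wU=-\cE^\kappa\,\frac{m'(c+\Gamma w)}{m'(c)} .
\end{equation}
The last quotient and $\beta$ both tend to $1$, locally uniformly in $w$.

\begin{lemma}\label{lem-layer}
Fix $M$. Then $(\beta-1)\chi_M$ and $(\beta-1)\varphi_M'$ tend to $0$ in $L^2(\RR)$,
and $\|\beta\varphi_M\|_{L^2}\le C/\kappa$. Moreover, uniformly in time,
\begin{equation}\label{Bkappa}
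B_M^\kappa:=-\frac i\pi\int\varphi_MG^\kappa_1\,dw
=A^\kappa-\frac i\pi\int\varphi_MU_1\,dw+o(1).
\end{equation}
\end{lemma}

\begin{proof}
On $|v-c|\le\kappa$ the function $\beta$ is bounded, and dominated convergence
applies. On $|v-c|\ge\kappa$ we have
$$
\int\beta^2w^{-4}dw\le\frac{\Gamma^3}{\kappa^4\mu(c)}\to0,\qquad
\int\beta^2w^{-2}dw=\frac\Gamma{\mu(c)}\int\frac{\mu\,dv}{(v-c)^2}.
$$
Since $\Gamma/\mu(c)\le C\kappa^{-4}$, the part $|v|\ge c/2$ of the last expression
tends to $0$, and the part $|v|\le c/2$ is at most $C\kappa^{-2}$. This proves the
first sentence. It also shows that
$\beta\varphi_M\mathbf 1_{|v|\ge c/2}\to\varphi_M$ in $L^2$.

By \eqref{bounds}, $G^\flat$ contributes $o(1)$ to \eqref{Bkappa}. It remains to
compute the contribution of $\beta U$ on $|v|\le c/2$. There
$$
\Gamma^{-1}\varphi_M(w)=-\frac1c-\frac v{c^2}+O\big(\kappa^3(1+v^2)\big).
$$
By \eqref{apriori} and \eqref{moment}, the integrals of $2mu_1$ and $2vmu_1$ over
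$|v|\le c/2$ equal $\rho_1$ and $j_1$, up to errors $O(\kappa^3\Gamma^2)$. Here $u_1$
is the Fourier coefficient in $x$. Therefore
$$
\int_{|v|\le c/2}\varphi_M\beta U_1\,dw
=-\frac{e^{ict}}{\Gamma\mu'(c)}\Big(\frac{\rho_1}c+\frac{j_1}{c^2}+O(\kappa^4\Gamma^2)\Big).
$$
Using $\rho_1=i\kappa^2E_1$ and \eqref{mu-c}, we see that this equals
$i\pi A^\kappa+o(1)$.
\end{proof}

\subsection{Equation on the amplitude}

The function $G^\kappa$ satisfies
$$
\pa_TG^\kappa+w\pa_yG^\kappa+\cE^\kappa\pa_wG^\kappa=-\cE^\kappa\,\frac{\mu'(v)}{\mu'(c)},
\qquad \int G^\kappa_k\,dw=\frac{ik\kappa^2}{\mu'(c)}\,\cE_k^\kappa .
$$
We integrate its $k$-th mode against $\varphi_M$. Since $w\varphi_M=1-\chi_M$ and
$\int\varphi_M\mu'(v)\,dw=\Re Z(c+i\Gamma M)$, we obtain the exact identity
\begin{equation}\label{exact}
\frac d{dT}\int\varphi_MG_k^\kappa
=\frac{\kappa^2k^2-\Re Z(c+i\Gamma M)}{\mu'(c)}\,\cE_k^\kappa
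+ik\int\chi_MG_k^\kappa+\int\varphi_M'(\cE^\kappa G^\kappa)_k .
\end{equation}
By \eqref{bounds} and Lemma \ref{lem-layer}, the two integrals on the right are
$O(1)$, and the integral on the left is $O(1/\kappa)$. These bounds are uniform in
$k$ and $T$.

We have $Z(c-i\Gamma)=\kappa^2$ and $\Im Z'(c)=\pi\mu''(c)=O(\Gamma)$. Taylor's formula
at $c$ then gives $\Re Z(c+i\Gamma M)=\kappa^2+O(\Gamma^2)$. For $k=1$, \eqref{exact}
thus reads
\begin{equation}\label{mode1}
\dot B_M^\kappa=\frac1\pi\int\chi_MU_1\,dw
-\frac i\pi\int\varphi_M'(\cE^\kappa U)_1\,dw+o(1).
\end{equation}

For $|k|\ge2$ and $M=1$, the coefficient of $\cE_k^\kappa$ in \eqref{exact} has modulus
at least $k^2/(C\kappa\Gamma)$. Solving for $\cE_k^\kappa$, we get
$\cE^\kappa_k=\pa_T\mathsf a_k+\mathsf b_k$, with $|\mathsf a_k|\le C\Gamma k^{-2}$ and
$|\mathsf b_k|\le C\Gamma|k|^{-1}$. In other words,
\begin{equation}\label{high}
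\cE^\kappa=2\Re\big(\cE_1^\kappa e^{iy}\big)+\pa_T\mathsf a+\mathsf b,\qquad
\|\mathsf a\|_{H^1_y}+\|\mathsf b\|_{L^2_y}\le C\Gamma .
\end{equation}

\subsection{Passing to the limit}

For $\varphi\in C_c^\infty(\RR)$, let $V^\kappa=\int\varphi\,U\,dw$. By \eqref{bounds} and
\eqref{eq-U}, $V^\kappa$ is bounded in $L^\infty_TL^2_y$. Also $\pa_TV^\kappa$ is
bounded in $L^\infty_TH^{-1}_y$, because $L^1(\TT)\subset H^{-1}(\TT)$. Hence, along a
subsequence, $U\to G$ weakly in $L^2$, locally uniformly in $T$. In particular
$G^\kappa(T)\to G(T)$ in distributions, and $G(0)=G^0$.

By \eqref{mode1}, the functions $B_M^\kappa$ are uniformly Lipschitz. By
\eqref{Bkappa}, $A^\kappa$ then converges locally uniformly, along a further
subsequence, to a continuous function $A$ with $A(0)=A^0$. The continuity
equation gives $\kappa^2\dot E_1=-j_1$, that is,
$$
2(\cE_1^\kappa-A^\kappa)=(1-\kappa c)\,\cE_1^\kappa-i\kappa\Gamma\,\pa_T\cE^\kappa_1 .
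$$
Thus $\cE_1^\kappa\to A$ weakly-$*$ in $L^\infty$. By \eqref{high}, $\cE^\kappa$
converges weakly to $\cE=2\Re(Ae^{iy})$.

We claim that $\cE^\kappa V^\kappa\to\cE\int\varphi\,G\,dw$ in distributions. For the first
term in \eqref{high}, this holds because each Fourier coefficient of $V^\kappa$
converges locally uniformly in $T$. The term $\mathsf bV^\kappa$ is $O(\Gamma)$ in
$L^1_y$. Finally,
$$
(\pa_T\mathsf a)V^\kappa=\pa_T(\mathsf aV^\kappa)-\mathsf a\,\pa_TV^\kappa
$$
tends to $0$ in distributions, by the $H^1$ bound on $\mathsf a$. This proves the
claim. It extends by density to every $\varphi\in L^2(\RR)$, since
$\|\cE^\kappa V^\kappa\|_{L^1_y}\le C\|\varphi\|_{L^2}$.

We can now pass to the limit in \eqref{eq-U} and \eqref{mode1}, and $(A,G)$ is a
solution of \eqref{SW}. Theorem \ref{theo-SW} follows once we prove uniqueness.

\subsection{Energy identities}

From now on, $\|\cdot\|$ is the norm of $L^2(\TT\times\RR)$. For any solution of
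\eqref{SW}, \eqref{weak} and the Cauchy-Schwarz inequality give
\begin{equation}\label{BM}
|A-B_M|\le CM^{-1/2}\|G\|,\qquad
|\dot B_M|\le C\big(M^{1/2}+|A|M^{-3/2}\big)\|G\| .
\end{equation}

\begin{lemma}\label{lem-flux}
Let $(A,G)$ be a solution of \eqref{SW}, or the difference of two solutions. For
every Lipschitz function $B(T)$,
$$
\lim_{M\to\infty}\int_0^T2\Re\Big(\overline{(A-B)}\int\chi_MG_1\,dw\Big)dT'
=\pi\Big[|A-B|^2\Big]_0^T+2\pi\int_0^T\Re\big(\overline{(A-B)}\,\dot B\big)dT' .
$$
\end{lemma}

\begin{proof}
By \eqref{weak}, $\int\chi_MG_1\,dw=\pi\dot B_M+O(M^{-3/2})$. Since $M^{1/2}\varphi_M$
tends weakly to $0$ in $L^2$, we have $A-B_M=o(M^{-1/2})$ at each time. Thus
$(A-B_M)\dot B_M$ is bounded by \eqref{BM}, and tends to $0$ pointwise. We may
therefore replace $A$ by $B_M$ on the left. It remains to use
$$
2\Re\big(\overline{(B_M-B)}\,\dot B_M\big)
=\frac d{dT}|B_M-B|^2+2\Re\big(\overline{(B_M-B)}\,\dot B\big)
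$$
and the locally uniform convergence $B_M\to A$.
\end{proof}

\begin{proposition}\label{prop-energy}
Solutions of \eqref{SW} with $G^0\in C_c^\infty$ are unique, and
\begin{equation}\label{cons}
|A(T)|^2+\frac1{2\pi}\|G(T)\|^2=|A^0|^2+\frac1{2\pi}\|G^0\|^2 .
\end{equation}
\end{proposition}

\begin{proof}
We have $|\chi_M'|\le\chi_M/M$, and
\begin{equation}\label{local}
\frac12\frac d{dT}\iint\chi_MG^2=-\iint\chi_M\cE G+\frac12\iint\chi_M'\cE G^2 .
\end{equation}
Since $\iint\chi_M\cE G=2\Re(\bar A\int\chi_MG_1\,dw)$, Lemma \ref{lem-flux} with $B=0$
gives \eqref{cons}.

Let $D=\pa_T+w\pa_y+\cE\pa_w$. Then $DG_y=-\cE_y(1+G_w)$ and $DG_w=-G_y$. Because
$\cE_{yy}=-\cE$, we have $\iint\chi_M\cE_yG_y=\iint\chi_M\cE G$. This term cancels
against \eqref{local}, and we obtain
$$
\frac d{dT}\iint\chi_M\big(G_y^2+G_w^2-G^2\big)
\le C\iint\chi_M\big(G_y^2+G_w^2+G^2\big),
$$
with $C$ independent of $M$. By Gronwall's lemma, $\|G_w\|$ is locally bounded in
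time.

Let $(A',G')$ be a second solution with the same data. Then
$D(G-G')=-(\cE-\cE')(1+G'_w)$. The same localized estimate and Lemma
\ref{lem-flux} give
$$
\frac12\|G-G'\|^2+\pi|A-A'|^2\le C\int_0^T\|G'_w\|\,|A-A'|\,\|G-G'\|\,dT' .
$$
Hence the two solutions coincide.
\end{proof}

\section{Arrest of the damping}

\subsection{Large solutions of the single-wave model}

\begin{proposition}\label{prop-arrest}
Let $(A,G)$ solve \eqref{SW} with $G^0=0$ and $|A^0|=K\ge1$. Then, with an absolute
constant $C$,
$$
K^2\big(1-CK^{-1/2}e^{CT}\big)\le|A(T)|^2\le K^2 .
$$
\end{proposition}

\begin{proof}
By \eqref{cons} we have $|A|\le K$ and $\|G\|\le CK$, and it suffices to prove that
$\|G\|^2\le CK^{3/2}e^{CT}$.

Let $R=\sqrt K$ be the width of the trapping region. We use $B=B_R$ as a slowly
varying substitute for $A$. By \eqref{BM},
\begin{equation}\label{slow}
|A-B|\le CR^{-1/2}\|G\|,\qquad |\dot B|\le CR^{1/2}\|G\| .
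\end{equation}
Let $\cE_B=2\Re(Be^{iy})=-\pa_yV$, where $V=2\Re(iBe^{iy})$. We have $|V|\le C_1K$ for
an absolute constant $C_1$. Take a smooth function $\zeta$, equal to $0$ on
$(-\infty,3C_1]$ and to $1$ on $[4C_1,\infty)$, and set
$$
\Theta=\operatorname{sgn}(w)\,\sqrt{w^2+2V}\;\zeta\Big(\frac{w^2+2V}K\Big),\qquad
P=\Theta-w .
$$
The function $\Theta$ vanishes near $w=0$. On each side of $w=0$ it is a function of
the energy in the potential $V$. Hence $w\pa_y\Theta+\cE_B\pa_w\Theta=0$. The
function $P$ is odd in $w$, and
$$
|P|\le\frac{CR^2}{R+|w|},\qquad |\pa_wP|\le\frac{CR^2}{(R+|w|)^2},\qquad
|\pa_TP|\le\frac{C|\dot B|}{R+|w|} .
$$
Together with \eqref{slow}, these bounds give
\begin{equation}\label{P}
\|P\|^2\le CR^3,\qquad
\|\pa_TP\|+|A-B|\,\|\pa_wP\|\le C\|G\|,\qquad
|A-B|\,|\dot B|\le C\|G\|^2 .
\end{equation}

Let $H=G-P=(w+G)-\Theta$. Since $D(w+G)=0$, we have
$$
DH=-(\cE-\cE_B)-\pa_TP-(\cE-\cE_B)\,\pa_wP .
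$$
We multiply by $\chi_MH$ and integrate. Because $P$ is odd in $w$, the first term
on the right contributes
$$
-\iint\chi_M(\cE-\cE_B)G=-2\Re\Big(\overline{(A-B)}\int\chi_MG_1\,dw\Big).
$$
We let $M\to\infty$ and apply Lemma \ref{lem-flux}. By \eqref{P}, the quantity
$\mathcal Y=\frac12\|H\|^2+\pi|A-B|^2$ satisfies
$$
\mathcal Y(T)\le\mathcal Y(0)+C\int_0^T\big(\|G\|\,\|H\|+\|G\|^2\big)dT' .
$$
At $T=0$ we have $A=B$ and $H=-P$, so $\mathcal Y(0)\le CR^3$. Moreover
$\|G\|^2\le4\mathcal Y+CR^3$. Gronwall's lemma gives $\mathcal Y\le CR^3e^{CT}$, and
hence $\|G\|^2\le CK^{3/2}e^{CT}$.
\end{proof}

\subsection{Proof of Theorem \ref{theo-arrest}}

The solution with data \eqref{datum} is the product of a one-dimensional solution
and a Maxwellian in $(v_2,\dots,v_d)$. We may therefore take $d=1$. The field is
then bounded by the mass, so the solution is global and keeps its Gaussian decay
in $v$.

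At $t=0$ we have $E_1=-2iK\Gamma^2$ and $j=0$. Hence $A^\kappa(0)=-iK$ and
$\mathcal F\le CK^2\kappa^2\Gamma^4$. Also
$$
G^\kappa(0)=\frac{4K\kappa^2\Gamma\,\mu(c+\Gamma w)}{\mu'(c)}\,\cos y\to0
$$
locally uniformly. By Theorem \ref{theo-SW}, $A^\kappa\to A$ locally uniformly,
where $A$ is as in Proposition \ref{prop-arrest}. If $\delta_0$ is small and $K_0$ is
large, that proposition gives
$$
|A(T)|\ge K\big(1-\tfrac12K^{-1/4}\big)\qquad\text{for }T\le\delta_0\log K .
$$

The solution is invariant under $(x,v)\mapsto(-x,-v)$. Thus $E_1$ and $j_1$ are
purely imaginary, and \eqref{scaled} gives
$$
E_1(\tau)=2i\Gamma^2\,\Im\big(A^\kappa(\Gamma\tau)e^{-ic\tau}\big).
$$
For $t\le\tau\le t+4\kappa$ we have $A^\kappa(\Gamma\tau)=A(\Gamma t)+o(1)$, uniformly in
$t\le\delta_0\Gamma^{-1}\log K$. On this interval the phase $c\tau$ varies by more
than $\pi$. Therefore
$$
\max_{t\le\tau\le t+4\kappa}|E_1(\tau)|=2\Gamma^2\big(|A(\Gamma t)|+o(1)\big)
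\ge\big(1-K^{-1/4}\big)|E_1(0)|
$$
for $\kappa$ small enough.\qed

\begin{thebibliography}{99}

\bibitem{BMT} N. J. Balmforth, P. J. Morrison, J.-L. Thiffeault, Pattern formation
in Hamiltonian systems with continuous spectra; a normal-form single-wave model,
arXiv:1303.0065.

\bibitem{BGL} C. Bardos, F. Golse, C. D. Levermore, Fluid dynamic limits of kinetic
equations II, \emph{Comm. Pure Appl. Math.} 46 (1993).

\bibitem{Bed} J. Bedrossian, Nonlinear echoes and Landau damping with insufficient
regularity, arXiv:1605.06841.

\bibitem{BMM} J. Bedrossian, N. Masmoudi, C. Mouhot, Landau damping: paraproducts
and Gevrey regularity, \emph{Ann. PDE} 2 (2016).

\bibitem{BMM2} J. Bedrossian, N. Masmoudi, C. Mouhot, Linearized wave-damping
structure of Vlasov-Poisson in $\RR^3$, \emph{SIAM J. Math. Anal.} 54 (2022).

\bibitem{BGHP} D. Bian, E. Grenier, W. Huang, B. Pausader, Stability and
instability of small BGK waves, arXiv:2601.10030.

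\bibitem{dC} D. del-Castillo-Negrete, Weakly nonlinear dynamics of electrostatic
perturbations in marginally stable plasmas, \emph{Phys. Plasmas} 5 (1998).

\bibitem{GNR} E. Grenier, T. T. Nguyen, I. Rodnianski, Landau damping for analytic
and Gevrey data, \emph{Math. Res. Lett.} 28 (2021).

\bibitem{HKNR} D. Han-Kwan, T. T. Nguyen, F. Rousset, On the linearized
Vlasov-Poisson system on the whole space around stable homogeneous equilibria,
\emph{Comm. Math. Phys.} 387 (2021).

\bibitem{HL} L.-B. He, Y. Luo, Large-box transition in nonlinear Landau damping for
the Vlasov-Yukawa equation, arXiv:2609.15238.

\bibitem{IPWW} A. D. Ionescu, B. Pausader, X. Wang, K. Widmayer, Nonlinear Landau
damping and wave operators in sharp Gevrey spaces, arXiv:2405.04473.

\bibitem{Is} M. B. Isichenko, Nonlinear Landau damping in collisionless plasma and
inviscid fluid, \emph{Phys. Rev. Lett.} 78 (1997).

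\bibitem{LD} C. Lancellotti, J. J. Dorning, Critical initial states in
collisionless plasmas, \emph{Phys. Rev. Lett.} 81 (1998).

\bibitem{Landau} L. Landau, On the vibrations of the electronic plasma,
\emph{J. Phys. USSR} 10 (1946).

\bibitem{Luo} Y. Luo, Infinitely many plasma echo cascades and Sobolev norm
divergence at the Gevrey-3 threshold, arXiv:2611.25540.

\bibitem{Man} G. Manfredi, Long-time behavior of nonlinear Landau damping,
\emph{Phys. Rev. Lett.} 79 (1997).

\bibitem{Mazitov} R. K. Mazitov, Damping of plasma waves, \emph{J. Appl. Mech. Tech.
Phys.} 6 (1965).

\bibitem{MV} C. Mouhot, C. Villani, On Landau damping, \emph{Acta Math.} 207 (2011).

\bibitem{ONeil} T. O'Neil, Collisionless damping of nonlinear plasma oscillations,
\emph{Phys. Fluids} 8 (1965).

\bibitem{OWM} T. M. O'Neil, J. H. Winfrey, J. H. Malmberg, Nonlinear interaction of
a small cold beam and a plasma, \emph{Phys. Fluids} 14 (1971).

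\end{thebibliography}

\end{document}
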